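# The algebraic spherical class conjecture and Eccles's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hưng's algebraic spherical class conjecture: the mod 2 Lannes–Zarati homomorphism vanishes in positive stems in every homological degree $s>2$. We also settle its generalization to arbitrary unstable modules. The generalization holds for the cohomology of every space, and for general modules it fails in exactly one bidegree, $s=3$ and stem $8$. We prove Eccles's conjecture for every space whose mod 2 cup squares vanish, in particular for every suspension, and we disprove it for $BSO(3)$.

## 1. Introduction

We work at the prime 2. Write $\mathbb F=\mathbb F_2$, let $A$ be the Steenrod algebra, and put $QX=\Omega^\infty\Sigma^\infty X$. The spherical class problem asks for the image of the Hurewicz map
$$h:\pi^s_*(X)=\pi_*(QX)\to H_*(QX;\mathbb F).$$

Lannes and Zarati [LZ] constructed its counterpart on the Adams $E_2$-page. For an $A$-module $M$, let $\Omega^\infty M=M/\langle Sq^ix: i>|x|\rangle$, and let $L_s$ be the left derived functors of $\Omega^\infty$. For unstable $M$ they proved
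$$L_s(\Sigma^{1-s}M)\cong\Sigma R_sM. \tag{1}$$
Here the Singer construction $R_sM$ is an unstable module. It vanishes below degree $2^sc$ if $M$ vanishes below degree $c$. The projection $\Omega^\infty\to\mathbb F\otimes_A-$ induces
$$\psi_s:R_sM\to \mathrm{Tor}^A_s(\mathbb F,M),$$
which sends degree $d$ to stem $d$, that is, to internal degree $d+s$. The *Lannes–Zarati homomorphism* $\varphi_s^M$ sends $z\in \mathrm{Ext}_A^s(M,\mathbb F)$ to $z\psi_s$.

### The conjectures and what was known

**Hưng's conjecture** [H1]. $\varphi_s^{\mathbb F}=0$ in positive stems for $s>2$.

This was known for $s=3,4$ [H1, H2, H3], for $s=5$ [HQT], for $s=6$ through stem 114 [LZ6], and on decomposable classes [HPe].

**The generalized algebraic conjecture** ([HT]; [HP, Conjecture 2]). The same holds for every unstable module $M$.

Hưng and Powell [HP] proved the weak form, in which $\varphi_s^M$ is restricted to the image of Singer's transfer.

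**Eccles's conjecture** (see [Z]). Let $X$ be a connected complex of finite type. If $h(\alpha)\neq0$, then $\alpha$ is detected by homology or by a primary operation in its mapping cone. Equivalently, $\alpha$ has Adams filtration at most 1.

The recent preprint [O] proves Curtis's conjecture for $Q_0S^0$ and deduces Eccles's conjecture for the spheres $X=S^n$.

### Results

Write $Sq_0x=Sq^{|x|}x$. Let $F(1)=\langle u,u^2,u^4,\dots\rangle\subset\mathbb F[u]$, where $|u|=1$.

**Theorem A.** *Let $M$ be an unstable $A$-module.*

1. *If $M$ is a suspension, then $\varphi^M_s=0$ for all $s\ge2$.*
2. *If $s\ge4$, then $\varphi_s^M=0$ in all positive stems.*
3. *In positive stems, the image of $\psi_3$ is spanned by the bar classes $[Sq^1|Sq^1|Sq^1]\,Sq_0^3x$ with $x\in M^1$. These lie in stem 8.*
4. *These classes vanish if $M$ is the reduced or unreduced cohomology of a space. For $M=F(1)$ and $x=u$, the class is nonzero.*

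In particular, Hưng's conjecture is true.

**Theorem B.** *Let $X$ be a connected complex of finite type with $x^2=0$ for all $x\in\tilde H^*(X;\mathbb F)$. Then $h$ vanishes on all classes of Adams filtration at least 2.*

*For an arbitrary connected $X$ of finite type, $h$ sends such classes to Pontryagin squares. So Eccles's conjecture always holds in odd degrees.*

**Theorem C.** *Eccles's conjecture is false. There is a class $\alpha\in\pi_8^s(BSO(3))$ of Adams filtration 2 with $h(\alpha)\ne0$. The same holds for the Grassmannian of oriented 3-planes in $\mathbb R^N$, for $N$ large.*

We do not settle the topological conjecture that $h$ kills filtration $>2$ for every space [HP, Conjecture 1]. It does not follow formally from Theorem A, since $h$ may raise filtration.

### Method

Our starting point is Konovalov's work [Ko]. Building on Lin [L], he computes James–Hopf maps on the lambda algebra, relates them to the unstable Hurewicz map, and conjectures a compatibility with the Adams differential. We construct a James–Hopf map directly on Tor (§3). It reduces all homological degrees to one family of classes in $\mathrm{Tor}_1$.

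The main observation is that these classes already exist for *free* $A$-modules, where we can compute them exactly by repeatedly halving degrees (§2). Passage to the last nonzero suspension, and a halving argument for ideals of Dickson algebras, also occur in [O]. We use no result of that paper.

## 2. A family of classes in Tor₁

### Conventions

Modules are graded and bounded below. Let $\bar A$ be the augmentation ideal, and put $T_s(M)=\mathrm{Tor}_s^A(\mathbb F,M)$. Thus $T_1(M)=\ker(\bar A\otimes_AM\to M)$; we call its elements cycles. If $Sq^1w=0$, let $\beta_s(w)\in T_s(M)$ be the class of $[Sq^1|\cdots|Sq^1]w$. It is zero if $w\in Sq^1M$.

Let $\Phi$ be the doubling functor, with $Sq^{2i}\Phi x=\Phi Sq^ix$. Let $E\subset A$ be the exterior algebra on the Milnor primitives $Q_i$, and put $I=A\bar E=\bar EA$. The algebra map $V:A\to A$ with $VSq^{2i}=Sq^i$ and $VSq^{2i+1}=0$ identifies $A/I$ with $A$.

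Since $E$ is a normal sub-Hopf algebra, $A/I$ acts on $T^E_s(Y)=\mathrm{Tor}^E_s(\mathbb F,Y)$. The map $T_s^E(Y)\to T_s(Y)$ kills the decomposables for this action. On
$$T_s^E(\Phi L)=T_s^E(\mathbb F)\otimes\Phi L$$
the action is diagonal, by conjugation on the first factor. The identity $Sq^cQ_i=Q_iSq^c+Q_{i+1}Sq^{c-2^{i+1}}$ gives, after regrading, the following identifications of modules over $A/I\cong A$:
$$T_1^E(\mathbb F)=F(1),\ \ [Q_i]=u^{2^i};\qquad T_2^E(\mathbb F)\subset F(1)\otimes F(1),\ \ [Q_0|Q_0]=u\otimes u. \tag{2}$$

We use Singer's functor $R$ on all $A$-modules [S, LZ, P]. The module $RM=\mathbb F[t]\otimes\Phi M$ is spanned by symbols $t^kPx$, additive in $x$ and of degree $k+2|x|$. The action is
$$Sq^c(t^kPx)=\sum_i\binom{k+|x|-i}{c-2i}t^{k+c-2i}P(Sq^ix), \tag{3}$$
where $\binom ej$ is the coefficient of $z^j$ in $(1+z)^e$, for any $e\in\mathbb Z$. We need these standard properties.

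- $R$ is exact, $RM/tRM=\Phi M$, and $\Sigma^{-1}R\Sigma M\cong tRM$ via $t^kP(\sigma x)\mapsto t^{k+1}Px$.
- The map $\epsilon:\Sigma RM\to M$, $t^kPx\mapsto Sq^{k+|x|+1}x$, is $A$-linear with cokernel $\Omega^\infty M$.
- For unstable $M$, the rule $Px=\sum_i t^{|x|-i}\otimes Sq^ix$ embeds $RM$ in $\mathbb F[t]\otimes M$. In this case $Sq_0(t^kPx)=t^{2k}P(Sq_0x)$.

### The cycles

Let $F_n=\Sigma^nA$, with generator $\iota$. Let $W(a,n)$ be the part of $T_1(RF_n)$ of degree $2a-1$. For $g\in W(a,n)$ and $x\in M^n$, write $g(x)\in T_1(RM)$ for the image of $g$ under $\iota\mapsto x$.

For $n,k\ge0$ and $a=2n+k+1$, put
$$\rho_k=\sum_{i=0}^k\binom ki\,Sq^{a+i}\otimes t^{k-i}P\iota\ \in\ \bar A\otimes_ARF_n.$$

**Lemma 2.1.** *$\rho_k\in W(a,n)$.*

*Proof.* Put $c=n-j$. By (3), the coefficient of $P(Sq^j\iota)$ in the image of $\rho_k$ is a power of $t$ times
$$\sum_i\binom ki\binom{k-i+c}{k+2c+1+i}.$$
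This is the coefficient of $z$ in $w^c(1+w)^k$, where $w=(1+z)/z^2$. The coefficient of $z$ in $w^e$ is $\binom e{2e+1}$, which is zero for every integer $e$. ∎

When $2^{r+1}$ divides $|\iota|$, put
$$g_r=\sum_{i=0}^{2^r-1}Sq^{2^r+i}\otimes t^{2^r-1-i}P\iota .$$
For $|\iota|=0$ this is $\rho_{2^r-1}$. For $c<2^{r+1}$, formula (3) depends on $|x|$ only modulo $2^{r+1}$. Hence $g_r$ is a cycle, and $g_r\in W(|\iota|+2^r,|\iota|)$. Note that $g_0(w)=\beta_1(Pw)$.

**Lemma 2.2 (halving).** *Let $a$ be even. If $n$ is odd, then $W(a,n)=0$. If $n$ is even, there is an injection $V:W(a,n)\to W(a/2,n/2)$ given by*
$$\theta\otimes t^{2k+1}P(\theta'\iota)\mapsto V\theta\otimes t^kP(V\theta'\,\iota),\qquad \theta\otimes t^{2k}Px\mapsto0 .$$

*Proof.* Let $Y=RF_n$. The sequence $I\to\bar A\to\bar A/I$ gives an exact sequence
$$T_1^E(Y)\to T_1(Y)\to \mathrm{Tor}_1^{A/I}(\mathbb F,Y/IY). \tag{4}$$
The $Q_i$ commute with $t^2$. The algebra $E[t^2]$ is exterior over $\mathbb F[t^2]$ on $Q_0$ and the elements $Q_i'=Q_i+t^{2^i}Q_{i-1}$, $i\ge1$. We have
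$$Q_0(t^kPx)=(k+|x|)\,t^{k+1}Px,\qquad Q'_i(t^kPx)=t^{k+1}P(Q_{i-1}x). \tag{5}$$

The first formula is a case of (3). For the second, first take $x\in\mathbb F[x_1,\dots,x_N]$ with $|x_j|=1$. There $P$ is multiplicative, $Q_i'$ is a derivation killing $t$, and $Q_i'(x_j^2+tx_j)=tP(x_j^{2^i})$. So the formula holds. In general, for fixed $i$, (3) lets us increase $|x|$ by a large power of 2. We may therefore take $x=\iota\in F_N$ with $N$ large. The map $\iota\mapsto x_1\cdots x_N$ is injective on $F_N$ through degree $2N$, which proves (5).

*The last term of (4).* By (5), the odd-degree part of $Y/IY$ is
$$\bigoplus_{k\text{ odd}}t^kP\big((F_n/IF_n)^{\rm even}\big).$$
It vanishes for odd $n$. For even $n$, (3) shows that $t^{2k+1}P(\theta\iota)\mapsto t^kP(V\theta\,\iota)$ identifies it with $\Sigma\Phi RF_{n/2}$. So in degree $2a-1$ the last term of (4) is $0$ or $W(a/2,n/2)$, respectively, and the map to it is $V$. It remains to show that the first map of (4) vanishes in this degree.

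*The first term of (4).* In $\bar E\otimes_EY$, use the generators $Q_0,Q_1',Q_2',\dots$ and the relations $Q\otimes Qy=0$ and $Q\otimes Q'y=Q'\otimes Qy$ among them. By (5), a cycle of odd degree is a sum, over even $k$, of cycles
$$\xi=Q_0\otimes t^kPx_0+\sum_{i\ge1}Q_i'\otimes t^kPx_i,\qquad |x_0|\,x_0+\sum_{i\ge1}Q_{i-1}x_i=0 .$$
Here $|x_i|=|x_0|+1-2^i$. We claim that $\xi=0$ if $k>0$.

- Suppose $|x_0|$ is odd. Then $t^kPx_i=Q_0(t^{k-1}Px_i)$ for $i\ge1$. Hence $\xi=Q_0\otimes t^kP(x_0+\sum Q_{i-1}x_i)=0$.
- Suppose $|x_0|$ is even. Then $t^kPx_0\in Q_0Y$, so the first term vanishes. Since $F_n$ is $E$-free, the relation $\sum Q_{i-1}x_i=0$ is a sum of exterior relations $Q_j(Q_jx)=0$ and $Q_j(Q_lx)+Q_l(Q_jx)=0$. By (5), the corresponding relations for $Q'_{j+1},Q'_{l+1}$ on $t^{k-1}Px$ give $\xi=0$.

Thus every odd-degree class is represented with $k=0$. Consequently the map $T_1^E(Y)\to T_1^E(\Phi F_n)=\bigoplus_i Q_i\otimes\Phi F_n$ is injective in odd degrees.

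In degree $2a-1$ we have $|x_0|=a-1$, which is odd. So $T_1^E(Y)$ is spanned in this degree by the classes
$$\xi_i(x)=Q_0\otimes P(Q_{i-1}x)+Q_i'\otimes Px,\qquad i\ge1,\ |x|\text{ even}.$$
Under (2), the image of $\xi_i(x)$ is
$$u\otimes Q_{i-1}x+u^{2^i}\otimes x=Q_{i-1}(u\otimes x).$$
Moreover $u\otimes x$ is the image of the cycle $Q_0\otimes Px$. By injectivity, $\xi_i(x)$ is decomposable in $T_1^E(Y)$. It therefore maps to zero in $T_1(Y)$. ∎

**Proposition 2.3.** *Let $2^r$ be the largest power of 2 dividing $a=2n+k+1$. In $W(a,n)$,*
$$\rho_k=\begin{cases}g_r(Sq^{\,n+k+1-2^r}\iota)&\text{if }2^r\mid n,\\0&\text{otherwise.}\end{cases}$$

*Proof.* Let $r=0$. Then $k$ is even, so only even $i$ occur in $\rho_k$, and $Sq^{a+i}=Sq^1Sq^{a+i-1}$. Thus $\rho_k=Sq^1\otimes v$ with $Sq^1v=0$. By (5), $v$ is congruent modulo $Sq^1RF_n$ to its $t^0$-component. By (3), that component is $P(Sq^{n+k}\iota)$, as required.

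Let $r>0$. If $n$ is odd, then $W(a,n)=0$. If $n$ is even, then $V\rho_k=\rho_{(k-1)/2}$ and $V(g_r(Sq^{2c}\iota))=g_{r-1}(Sq^c\iota)$. Apply induction and Lemma 2.2. ∎

If $2^r\mid n$, then $2^r\mid k+1$. The square in Proposition 2.3 then has index at least $n$, and instability gives the following.

**Corollary 2.4.** *Let $M$ be unstable and $x\in M^n$, with $r$ as above. Then $\rho_k(x)=g_r(Sq_0x)$ if $k=2^r-1$, and $\rho_k(x)=0$ otherwise.* ∎

### Two refinements

The first is needed for Theorem B. Let $\rho'_k\in\bar A\otimes_AtRF_n$ be the sum defining $\rho_k$ with the term $i=k$ omitted.

**Lemma 2.5.** *Suppose $k$ is odd and $2^r\mid n$. If $M$ is unstable, $x\in M^n$ and $Sq_0x=0$, then $\rho'_k(x)=0$ in $\bar A\otimes_AtRM$.*

*Proof.* The kernel $K$ of $F_n\to M$ contains $Sq^j\iota$ for $j\ge n$. Work in $\bar A\otimes_ARF_n$ modulo the image of $\bar A\otimes_AtRK$. By (3), the omitted term is
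$$Sq^1\otimes Sq^{2n+2k}P\iota\equiv Sq^1\otimes P(Sq^{n+k}\iota).$$
Put $c=n+k+1-2^r$. Since $Sq^c\iota\in K$, we also have
$$g_r(Sq^c\iota)\equiv Sq^1\otimes P(Sq^{2^r-1}Sq^c\iota).$$
As $2^r\mid c$, the Adem relation gives $Sq^{2^r-1}Sq^c=Sq^{n+k}$. Its other coefficients are $\binom{2^r-1-j}{j}=0$ for $j>0$. By Proposition 2.3, $\rho'_k\equiv0$.

Finally, $\bar A\otimes_AtRF_n\to\bar A\otimes_ARF_n$ is injective in odd degrees. Indeed, its kernel is a quotient of $T_2(\Phi F_n)=\Sigma^{2n}T_2^E(\mathbb F)$, which is concentrated in even degrees. So $\rho_k'$ comes from $\bar A\otimes_AtRK$ already in $\bar A\otimes_AtRF_n$. ∎

The second isolates the exceptional stem in Theorem A.

**Lemma 2.6.** *If $x\in M^m$ and $m\ge2$, then $\rho_0(Px)=0$ in $T_1(RRM)$.*

*Proof.* Let $y$ have even degree $2e$ in any module $L$. We first prove
$$g_0(Sq^{2l}y)=g_0(Sq^2Sq^{2l-2}y)\qquad(l\ge1), \tag{6}$$
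$$g_0(Sq^2y)=e\,\big(Sq^2\otimes t^3Py+Sq^1\otimes t^2PSq^1y\big). \tag{7}$$

For (6), use the sequence $0\to\Sigma^{-1}RL\to R\Sigma^{-1}L\to\Phi\Sigma^{-1}L\to0$. For $w\in L$ of even degree, its connecting map sends $\beta_2(\Phi\sigma^{-1}w)$ to $g_0(w)$. By (2), the former class is the image of $(u\otimes u)\otimes\sigma^{-1}w\in T_2^E(\Phi\Sigma^{-1}L)$.

In a tensor product of modules, $b\otimes\theta y\equiv\chi(\theta)b\otimes y$ modulo decomposables, where $\chi$ is the antipode. Hence $g_0(\theta y)$ depends on $\theta$ only through $\chi(\theta)(u\otimes u)$. Since $\chi(Sq)u=\sum_i u^{2^i}$, both operations in (6) give
$$\sum_{i,j\ge1,\ \ 2^i+2^j=2l+2}u^{2^i}\otimes u^{2^j}.$$

For (7), note that $Sq^1\otimes t^4Py=0$. Apply $Sq^1Sq^4=Sq^2Sq^3+Sq^4Sq^1$ to $Py$, and $Sq^2Sq^2=Sq^1Sq^2Sq^1$ to $tPy$. By (3), this gives
$$g_0(Sq^2y)+(e+1)\,Sq^1\otimes t^2PSq^1y=Sq^2\otimes tPSq^1y,$$
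$$Sq^2\otimes tPSq^1y+e\,Sq^2\otimes t^3Py=Sq^1\otimes t^2PSq^1y.$$
Their sum is (7).

Now put $v=Px$. By Proposition 2.3 and (6),
$$\rho_0(v)=g_0(Sq^{2m}v)=g_0(Sq^2Sq^{2m-2}v).$$
If $m$ is even, then $Sq^2Sq^{2m-2}=Sq^{2m-1}Sq^1$ and $Sq^1v=0$. So $\rho_0(v)=0$.

Let $m\ge3$ be odd. We have $g_1=Sq^2\otimes tP\iota+Sq^1\otimes PSq^1\iota$. By (7) and the inclusion $\Sigma^{-2}R\Sigma^2=t^2R\subset R$, the class $\rho_0(v)$ is an image of
$$g_1(Sq^{2m-2}\iota)\in W(4m+2,\,2m+2).$$
The injection $V$ sends this to $g_0(Sq^{m-1}\iota)$ with $|\iota|=m+1$. By (6), that equals $g_0(Sq^2Sq^{m-3}\iota)$. It vanishes by (7), because $|Sq^{m-3}\iota|=2m-2$ is divisible by 4. ∎

## 3. An algebraic James–Hopf map

Let $M$ be unstable, and let $C\to M$ be a free resolution in nonnegative internal degrees. For a free module $F$ there is the standard exact sequence
$$0\to\Phi\Omega^\infty\Sigma F\xrightarrow{Sq_0}\Omega^\infty\Sigma F\to\Sigma\Omega^\infty F\to0. \tag{8}$$
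Apply it to $\Sigma^{1-s}C$, with $s\ge1$. By (1), and because $Sq_0$ vanishes on suspensions, the long exact sequence yields
$$0\to\Sigma^{-1}R_s\Sigma M\to R_sM\to\Phi R_{s-1}M\to0. \tag{9}$$
The restriction of $\psi_s$ to the first term is the map $\psi_s$ of $\Sigma M$.

**Construction.** Let $C'$ be a nonnegatively graded complex of free modules, and let $c:C'\to\Sigma RC$ be a chain map. Since $\epsilon:\Sigma RM\to M$ is zero, we can write $\epsilon c=dH+Hd$.

Let $G$ be $\mathbb F\otimes_A-$, or $\Omega^\infty\Sigma^{-j}$ with $j\ge0$. Then $G(\epsilon)=0$, so $G(H)$ is a chain map of degree one. The induced maps
$$H_k(GC')\to H_{k+1}(GC)$$
depend only on the homotopy class of $c$. Indeed, two choices of $H$ differ by a chain map of degree one, which is null-homotopic because $C$ is acyclic in positive degrees. Changing $c$ by a homotopy $b$ changes $H$ by $\epsilon b$, which $G$ kills.

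Take $C'$ to be a free resolution of $\Sigma RM$, with $c$ lifting the identity. We obtain natural maps
$$J:T_k(RM)\to T_{k+1}(M),\qquad \tau_k:R_kRM\to R_{k+1}M,\qquad \psi_{k+1}\tau_k=J\psi_k .$$
Here $\tau_k$ comes from $G=\Omega^\infty\Sigma^{-k}$. Any other pair $(C',c)$ factors through this one up to homotopy, so it may be used to compute values of $J$ and $\tau_k$.

Write $R^s$ for the $s$-fold iterate of $R$. Let $\pi$ be the composite of the maps $\tau_k$:
$$\pi:R^sM\to R_1R^{s-1}M\to R_2R^{s-2}M\to\dots\to R_sM .$$
Let $S_s\subset R^sM$ be the image of $\Sigma^{-1}R^s\Sigma M$. Thus $S_0=M$ and $S_s=tRS_{s-1}$. In $tR^sM$, the letter $t$ denotes the outermost variable.

**Proposition 3.1.** *Let $s\geq1$.*

1. *For $u\in R^{s-1}M$, we have $\psi_s\pi(t^jPu)=J^{s-1}(Sq^{j+|u|+1}\otimes u)$.*
2. *The maps $\pi$ carry the diagram $\Sigma^{-1}R^s\Sigma M\to R^sM\to\Phi R^{s-1}M$ to the sequence (9).*
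3. *The map $\pi$ is surjective.*
4. *If $w\in M$ has even degree and $k\geq1$, then $J\beta_k(Pw)=\beta_{k+1}(Sq_0w)$.*

*Proof.* Let $\tilde x\in C_0$ lift $x\in M$. By construction, $\tau_0(t^jPx)$ is represented by an element of $C_1$ with boundary $Sq^{j+|x|+1}\tilde x$. This gives parts 1 and 2 for $s=1$. Part 1 follows in general from $\psi_{k+1}\tau_k=J\psi_k$.

For $k\ge1$, the homotopy $H$ induces a map between the sequences (8) for $\Sigma^{-k}C'$ and $\Sigma^{-k}C$. So $\tau_k$ is part of a map of sequences (9), with $\Phi\tau_{k-1}$ on the right. On the left is a map $R_k\Sigma RM\to R_{k+1}\Sigma M$. Its composite with $R_kR\Sigma M\to R_k\Sigma RM$ is the map $\tau_k$ of $\Sigma M$. This holds because $R\Sigma C\to\Sigma RC$ is compatible with the two maps $\epsilon$, so the same null-homotopy computes both. Part 2 follows.

For part 3, use induction on $s$. By part 2, the cokernel of $\pi$ for $M$ is a quotient of the desuspended cokernel for $\Sigma M$. Iterating, it is a quotient of $\Sigma^{-j}R_s\Sigma^jM$ for every $j$. This module vanishes below degree $(2^s-1)j$, so the cokernel is zero.

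For part 4, let $B$ be the free complex on generators $b_i$, $i\geq0$, with $db_{i+1}=Sq^1b_i$. Define $c:B\to\Sigma RC$ by $c(b_0)=P\tilde w$ and $c(b_i)=0$ for $i>0$. Choose elements $e_i\in C_i$ with $e_0=Sq^{|w|}\tilde w$ and $de_{i+1}=Sq^1e_i$. Then $e_i$ represents $\beta_i(Sq_0w)$, and $H(b_i)=e_{i+1}$ is a null-homotopy of $\epsilon c$. ∎

Call a linear form on $R^sM$ *symmetric* if it factors through $\pi$. Parts 2 and 3, with the exactness of (9), give the following.

**Corollary 3.2.** *If a symmetric form $\mu$ on $R^sM$ vanishes on $S_s$, then it vanishes on $tR^sM$, and $u\mapsto\mu(Pu)$ is a symmetric form on $R^{s-1}M$.* ∎

## 4. Proof of Theorem A

Let $s\ge2$, and let $z\in\mathrm{Ext}^s_A(M,\mathbb F)$ have stem $d$. Put
$$N=R^{s-2}M,\qquad \mu=z\psi_s\pi,\qquad f=zJ^{s-1}:T_1(RN)\to\mathbb F.$$
Since $\pi$ is onto, $\varphi_s^M(z)=0$ if and only if $\mu=0$. By Proposition 3.1(1),
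$$f(\rho_k(v))=\sum_i\binom ki\,\mu\big(t^{2i}P(t^{k-i}Pv)\big),\qquad v\in N.$$
If $\varphi_s^{\Sigma M}(z)=0$, then $\mu$ vanishes on $S_s$. In that case Corollary 3.2 gives
$$\mu(tR^sM)=0,\qquad \mu\big(P(t^kPv)\big)=f(\rho_k(v)). \tag{10}$$

**Part 1.** Suppose $M$ is a suspension and $\varphi^M_s(z)\ne0$. By connectivity, $\varphi_s^{\Sigma^jM}(z)=0$ for large $j$. Replace $M$ by its last suspension for which the value is nonzero. Then (10) holds. But $Sq_0$ vanishes on $M$, hence on $N$. Corollary 2.4 gives $\rho_k(v)=0$ for all $k$ and $v$. So $\mu=0$, a contradiction.

**Parts 2 and 3.** Let $M$ be arbitrary, $s\ge3$ and $d>0$. By part 1, (10) holds. In particular $\mu=0$ if $d$ is odd.

Write $d=2(a-1)$, and let $2^r$ be the largest power of 2 dividing $a$. The form $\mu_1(u)=\mu(Pu)$ on $RN$ is symmetric, by Corollary 3.2. In degree $a-1$, Corollary 2.4 gives
$$\mu_1(t^kPv)=\begin{cases}f(g_r(Sq_0v))&k=2^r-1,\\0&\text{otherwise.}\end{cases}$$

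Write $N=RN'$. We claim that $\mu_1$ vanishes on $R(tN)$. Let $v=t^jPx$ with $j\ge1$. Then
$$Sq_0v=t^{2j}P(Sq_0x)=Sq^1\big(t^{2j-1}P(Sq_0x)\big),$$
and likewise $Sq_0^2v\in Sq^1N$.

- If $r\ge1$, then $g_r(Sq^1\iota)\in W(a,a-2^r-1)=0$ by Lemma 2.2. Hence $g_r(Sq_0v)=0$.
- If $r=0$, then $Jg_0(Sq_0v)=\beta_2(Sq_0^2v)=0$ by Proposition 3.1(4).

This proves the claim.

Since $S_{s-1}\subset R(tN)$, Corollary 3.2 shows that $\mu_1$ also vanishes on $tRN$. So $\mu$ is determined by its values on the elements $PPPx$ with $x\in N'$ and $d=8|x|$. By (10), Corollary 2.4 and Proposition 3.1(4),
$$\mu(PPPx)=f(\rho_0(Px))=zJ^{s-3}\beta_3(Sq_0^3x). \tag{11}$$
By Lemma 2.6, this vanishes unless $|x|=1$.

For $s=3$ we have shown that $z\psi_3=0$ exactly when $z$ kills every $\beta_3(Sq_0^3x)$ with $x\in M^1$. This is part 3.

For $s\ge4$, an element of degree 1 in $N'=R^{s-3}M$ has the form $x=tPx_0$ with $|x_0|=0$. Then $Sq_0^3x=t^8Px_0=Sq^1(t^7Px_0)$, so (11) vanishes. This is part 2.

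**Part 4.** In the cohomology of a space, $Sq_0^3x=x^8=Sq^1(x^7)$ for $|x|=1$. So $\beta_3(Sq_0^3x)=0$.

Recall that in stems 1 to 6, $\mathrm{Ext}_A(\mathbb F,\mathbb F)$ has basis
$$h_1,\quad h_1^2,\quad h_2,\quad h_0h_2,\quad h_0^2h_2=h_1^3,\quad h_2^2. \tag{12}$$
Consider the quotient $M=\langle u,u^2,u^4,u^8\rangle$ of $F(1)$, and the exact sequence
$$T_4(M/\langle u^8\rangle)\to T_3(\langle u^8\rangle)\to T_3(M).$$
In internal degree 11, the first group is built from $T_4(\mathbb F)$ in stems 6, 5 and 3. It is zero by (12). Hence $\beta_3(u^8)\ne0$ in $T_3(M)$, and therefore in $T_3(F(1))$. ∎

## 5. Proof of Theorem B

### Classical input

Let $X$ be connected and of finite type. Put $M=\tilde H^*X$ and $D_wX=(X^{\wedge w})_{h\Sigma_w}$. The Snaith splitting $\Sigma^\infty QX\simeq\bigvee_w\Sigma^\infty D_wX$ decomposes $h$ as $\sum_w h_w$, compatibly with suspension [K1]. The component $h_1$ is the stable Hurewicz map. The *leading weight* of $\alpha$ is the least $w$ with $h_w(\alpha)\neq0$. Let $j:QX\to QD_2X$ be the James–Hopf map.

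We use the following facts; see [K2] and [K3, §2].

**(F1)** The stable component $D_wX\to D_iX\wedge D_{i'}X$ of the diagonal of $QX$ is null for $w>i+i'$, and is the transfer for $w=i+i'$. Likewise, the component $D_wX\to D_iD_2X$ of $j$ is null for $w>2i$, and is the transfer for $w=2i$.

**(F2)** A class in $\tilde H_*D_wX$ killed by all transfers to $D_iX\wedge D_{w-i}X$, $0<i<w$, is zero unless $w=2^s$. For $w=2^s$, these classes form the image of the Steenrod diagonal $B(\mathbb Z/2)^s_+\wedge X\to D_wX$. For $w=4$, their transfers to $D_2D_2X$ lie in the image of the iterated Steenrod diagonal.

Spherical classes are primitive. So (F1) shows that (F2) applies to $h_w(\alpha)$ whenever the lower components vanish. In particular the leading weight is a power of 2.

If the leading weight is $w\ge2$, then $j\alpha$ has leading weight $w/2$, and $h_{w/2}(j\alpha)$ is the transfer of $h_w(\alpha)$. Here we use that $\Sigma_2\wr\Sigma_{w/2}$ has odd index in $\Sigma_w$, so the transfer is split by the natural map $D_{w/2}D_2X\to D_wX$.

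The module $\tilde H^*D_2X$ is spanned by transfers from $X\wedge X$ and by classes $t^kPx$, where now $Px$ is the external square. The Steenrod diagonal maps it onto $RM$. The classes with $k\ge1$ span a submodule isomorphic to $tRM$. If $Sq_0$ vanishes on $M$, it vanishes on all these generators, and hence on $\tilde H^*D_2X$.

If $\gamma\in\pi_d^s(Y)$ has $h_1(\gamma)=0$, its mapping cone defines an $\mathrm{Ext}^1$ class. We regard this class as a form $e_\gamma$ on $T_1(\tilde H^*Y)$. The next lemma is classical.

**Lemma 5.1.** *For $u\in \tilde H^nY$ and $d=2n+k$ with $k\geq0$,*
$$\langle t^kPu,h_2(\gamma)\rangle=e_\gamma(Sq^{n+k+1}\otimes u).$$

*Proof.* Suspending $k$ times reduces to $k=0$, and naturality reduces to $Y=K(\mathbb Z/2,n)$. Here $\pi^s_{2n}(Y)=\mathbb Z/2$, detected by the functional operation $Sq^{n+1}$ [B]. So it suffices to find one class on which the left side is nonzero.

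Take $\gamma_0\in\pi^s_{2n}(S^n\times S^n)$ of degree one on the top cell, with trivial projection to both factors. Primitivity of $h(\gamma_0)$ and the two projections force $h_2(\gamma_0)=x_1x_2$, the Pontryagin product of the two $n$-cells. The map $S^n\times S^n\to Y$ that is nontrivial on both factors sends this to the square of the bottom class. That square pairs nontrivially with $Pu$. ∎

### The proof

Suppose all squares in $M$ vanish, $\alpha$ has filtration at least 2, and $h(\alpha)\ne0$. Then $h_1(\alpha)=0$ and $e_\alpha=0$. So $h_2(\alpha)=0$ by Lemma 5.1 and (F2), and the leading weight is $2^s$ with $s\ge2$.

Applying $j$ exactly $s-2$ times gives a class of leading weight 4 on a space with vanishing squares. It therefore suffices to prove the following, in which nothing is assumed about Adams filtration.

**Proposition 5.2.** *If all squares in $\tilde H^*X$ vanish, no class $\alpha\in\pi_*^s(X)$ has leading weight 4.*

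*Proof.* Suppose $\alpha$ has leading weight 4. After suspending, we may assume $h_4(\alpha)\neq0$ and $h_4(\Sigma\alpha)=0$.

The image of $\tilde H^*D_4X$ under the Steenrod diagonal is
$$R_2M=\mathbb F[p,q]\cdot PPM\ \subset\ RRM\ \subset\ \mathbb F[t_1,t_2]\otimes M ,$$
where $p=t_1t_2(t_1+t_2)$ and $q=t_1^2+t_1t_2+t_2^2$. Indeed, the image lies in the $GL_2(\mathbb F)$-invariants of $RRM$, and $q,p$ are Stiefel–Whitney classes of the permutation representation. Suspension corresponds to the submodule $pR_2M$. In our notation,
$$q^kPPx=\sum_i\binom ki\,t^{2i}P(t^{k-i}Px).$$

By (F2), $h_4(\alpha)$ is a form $\lambda$ on $R_2M$. It kills $pR_2M$. It also kills $\bar AR_2M$, since it is stably spherical. The map $RRM\to\Phi RM$ identifies $R_2M/pR_2M$ with $\Phi RM$. Hence
$$y(t^kPx)=\lambda(q^kPPx)$$
defines a nonzero form $y$ on $RM$ that kills $\bar ARM$. Let $a-1$ be its degree, and let $2^r$ be the largest power of 2 dividing $a$.

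Put $\gamma=j\alpha$. Then $h_1(\gamma)=0$, and $h_2(\gamma)$ is a form on $RRM$ extending $\lambda$. Lemma 5.1 for $Y=D_2X$ gives
$$y(t^kPx)=e_\gamma\Big(\sum_i\binom ki\,Sq^{a+i}\otimes t^{k-i}Px\Big), \tag{13}$$
where the sum lies in $T_1(\tilde H^*D_2X)$.

Choose $x$ of maximal degree $n$ with $y(t^kPx)\ne0$, so that $a=2n+k+1$. We claim $2^r\mid n$. Otherwise, let $c<2^r$ be the largest power of 2 dividing $n$. Then $2c\mid k+1$, so $c\le k$ and $k-c+n\equiv-1 \pmod{2c}$. By (3) and the maximality of $n$,
$$0=y\big(Sq^c(t^{k-c}Px)\big)=\binom{k-c+n}{c}\,y(t^kPx)=y(t^kPx).$$
This contradiction proves the claim.

Now consider (13). A term with $a+i$ odd equals $Sq^1\otimes Sq^{a+i-1}(t^{k-i}Px)$. It is zero, because $|t^{k-i}Px|=a-1-i$ and $\tilde H^*D_2X$ is unstable with $Sq_0=0$.

If $k$ is even, this accounts for every term. If $k$ is odd, it accounts for the term $i=k$. The remaining sum is then the image of $\rho'_k(x)\in\bar A\otimes_AtRM$, which is zero by Lemma 2.5. In both cases $y(t^kPx)=0$, a contradiction. ∎

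This proves the first assertion of Theorem B.

For the second, apply the first to $\Sigma X$. It shows that $h(\alpha)$ is killed by the homology suspension. The kernel of the homology suspension on $\tilde H_*QX$ consists of the decomposables [CLM, Part I]. By the Milnor–Moore theorem, a decomposable primitive is a square. ∎

## 6. Proof of Theorem C

Let $X=BSO(3)$, so that $H^*X=\mathbb F[w_2,w_3]$ with $Sq^1w_2=w_3$ and $Sq^2w_3=w_2w_3$. Put $M=\tilde H^*X$. The elements
$$w_2^3+w_3^2,\qquad w_2^2w_3,\qquad w_2^4+w_2w_3^2,$$
together with everything of degree at least 9, span a submodule. The quotient $M'$ has basis $w_2,\ w_3,\ w_2^2,\ w_2w_3,\ w_3^2,\ w_2^4$, in degrees $2,3,4,5,6,8$.

**An Ext class.** Compute $\mathrm{Ext}^{3,10}_A(M'/\langle w_2^4\rangle,\mathbb F)$ by filtering the module by degree. By (12), the only possible contribution is $h_1^3$ on the 4-cell. Since $Sq^2w_2^2=w_3^2$, $Sq^1w_2^2=0$ and $h_0h_1^2=0$, it is the boundary of $h_1^2$ on the 6-cell. So the group is zero.

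Hence $h_0^2$ on the 8-cell lifts to $\mathrm{Ext}^{2,10}_A(M',\mathbb F)$. Let $z\in\mathrm{Ext}^{2,10}_A(M,\mathbb F)$ be the pullback of a lift. The Pontryagin class $p_1^2$ reduces to $w_2^4$. Therefore the map $p_1^2:\Sigma^\infty X\to\Sigma^8H\mathbb Z$ sends $z$ to $h_0^2$.

**It survives.** By (12), the only possible classes in stem 7 and filtration $s\ge4$ are the $h_0^s$ on the 7-cell. These do not lift to $\mathrm{Ext}_A(M,\mathbb F)$, because $w_2^2w_3=Sq^1w_2^3$. So $z$ supports no Adams differential. It is not a boundary, since its image $h_0^2$ is not. Thus $z$ detects a class $\alpha\in\pi_8^s(X)$ of filtration 2 with
$$\langle p_1^2,\alpha\rangle\equiv4\pmod 8 .$$

**Its Hurewicz image is nonzero.** Extend $BSO(3)\to BO$ to an infinite loop map $QX\to BO$. Let $\xi\in\widetilde{KO}(S^8)\cong\mathbb Z$ be the image of $\alpha$.

The complexified universal 3-plane bundle has Chern character $1+e^x+e^{-x}$, where $x^2=p_1$. Its component of degree 8 is $p_1^2/12$. Hence the integer
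$$\langle \mathrm{ch}(\xi\otimes\mathbb C),[S^8]\rangle=\langle p_1^2,\alpha\rangle/12$$
is odd, and $\xi$ is an odd multiple of a generator.

The homomorphism $w_8:\widetilde{KO}(S^8)\to\mathbb F$ is nonzero, as the octonionic Hopf bundle shows. So $w_8(\xi)\ne0$. The composite $S^8\to QX\to BO$ is therefore nonzero in mod 2 homology, and $h(\alpha)\ne0$.

The argument uses the cohomology of $X$ only in a finite range of degrees. It applies unchanged to the Grassmannian of oriented 3-planes in $\mathbb R^N$ for large $N$. ∎

## References

- [B] E. H. Brown, *Generalizations of the Kervaire invariant*, Ann. of Math. 95 (1972).
- [CLM] F. R. Cohen, T. J. Lada, J. P. May, *The homology of iterated loop spaces*, Lecture Notes in Math. 533 (1976).
- [H1] N. H. V. Hưng, *Spherical classes and the algebraic transfer*, Trans. Amer. Math. Soc. 349 (1997).
- [H2] N. H. V. Hưng, *The weak conjecture on spherical classes*, Math. Z. 231 (1999).
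- [H3] N. H. V. Hưng, *On triviality of Dickson invariants in the homology of the Steenrod algebra*, Math. Proc. Cambridge Philos. Soc. 134 (2003).
- [HPe] N. H. V. Hưng, F. P. Peterson, *Spherical classes and the Dickson algebra*, Math. Proc. Cambridge Philos. Soc. 124 (1998).
- [HP] N. H. V. Hưng, G. Powell, *The A-decomposability of the Singer construction*, arXiv:1606.09443.
- [HQT] N. H. V. Hưng, V. T. N. Quỳnh, N. A. Tuấn, *On the vanishing of the Lannes–Zarati homomorphism*, C. R. Math. 352 (2014).
- [HT] N. H. V. Hưng, N. A. Tuấn, *The generalized algebraic conjecture on spherical classes*, Manuscripta Math. 162 (2020).
- [Ko] N. Konovalov, *Algebraic Goodwillie spectral sequence*, arXiv:2303.06240.
- [K1] N. J. Kuhn, *The geometry of the James–Hopf maps*, Pacific J. Math. 102 (1982).
- [K2] N. J. Kuhn, *The homology of the James–Hopf maps*, Illinois J. Math. 27 (1983).
- [K3] N. J. Kuhn, *The Whitehead conjecture, the tower of $S^1$ conjecture, and Hecke algebras of type A*, arXiv:1308.4441.
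- [L] W.-H. Lin, *The algebraic Kahn–Priddy theorem*, Pacific J. Math. 96 (1981).
- [LZ] J. Lannes, S. Zarati, *Sur les foncteurs dérivés de la déstabilisation*, Math. Z. 194 (1987).
- [LZ6] *On behavior of the Lannes–Zarati homomorphism*, arXiv:1510.07802.
- [O] OpenAI, *The stable Hurewicz image of the sphere at two*, preprint (September 2026), github.com/openai/math.
- [P] G. Powell, *On the derived functors of destabilization and of iterated loop functors*, arXiv:1503.08620.
- [S] W. M. Singer, *On the localization of modules over the Steenrod algebra*, J. Pure Appl. Algebra 16 (1980).
- [Z] H. Zare, *On the Hurewicz homomorphism on the extensions of ideals in $\pi_*^s$ and spherical classes in $H_*Q_0S^0$*, arXiv:1504.06752, Conjecture 2.
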